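\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\al}{\alpha}
\newcommand{\te}{\theta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pd}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Hs}{\dot H^{-s}}
\newcommand{\ls}{\lesssim}
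\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Weak density of smooth stationary solutions to SQG]{Smooth compactly supported stationary solutions\\ to SQG are weakly dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every state of finite Hamiltonian is a weak limit of $C^\infty$, compactly supported stationary solutions to the surface quasi-geostrophic (SQG) equation that have no symmetry. These solutions are dense in $H^\sigma(\RR^2)$ for $\sigma<-\frac12$ and nowhere dense for $\sigma\geq-\frac12$. We also show that every radial state in $L^p$, $1\leq p<\infty$, is a strong limit of nonradial smooth compactly supported stationary solutions, which can be taken nonnegative if the state is. The results hold for all the generalized SQG equations $\psi=(-\Delta)^{-s}\te$, $0<s<1$, with threshold $\sigma=-s$. The main construction is a lattice of small vortices whose high-order multipoles transmit prescribed forces.
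\end{abstract}

\maketitle

\section{Introduction}

The generalized surface quasi-geostrophic equations describe a scalar $\te$ transported by an incompressible flow that it generates itself:
\begin{equation}\label{E.SQG}
\left\{
\begin{aligned}
&\pd_t\te+\nabla^\perp\psi\cdot\nabla\te=0 &&\text{in }\RR^2\times(0,T)\,,\\
&\psi=(-\Delta)^{-s}\te &&\text{in }\RR^2\times[0,T)\,.
\end{aligned}
\right.
\end{equation}
The value $s=\frac12$ gives the SQG equation of geophysical fluid dynamics \cite{CMT}, and $s=1$ gives the 2D Euler equation. In this paper $s\in(0,1)$ is arbitrary. The Hamiltonian of \eqref{E.SQG} is $\int\te\psi\,dx=\|\te\|_{\Hs}^2$.

Smooth solutions to \eqref{E.SQG} that rotate or travel rigidly were found in \cite{CCGS,GrS,ADPMW}. We are interested in those that do not move, and more precisely in the set
\[
\cS:=\big\{\te\in C_c^\infty(\RR^2):\ \nabla^\perp(-\Delta)^{-s}\te\cdot\nabla\te=0\big\}\,.
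\]
Its elements have finite kinetic energy $\|\nabla\psi\|_{L^2}^2$, and it contains every radial function in $C_c^\infty$. Conversely, G\'omez-Serrano, Park, Shi and Yao \cite{GSPSY} proved that a nonnegative element of $\cS$ with simply connected superlevel sets is radial. For $s=1$ they showed that nonnegativity alone suffices.

Nonradial stationary solutions are known among patches \cite{GS,HW,Cuba}, which are discontinuous, and among homogeneous functions \cite{AGJ,PC}, which have infinite energy. The first smooth ones with finite kinetic energy are due to Castro, Fern\'andez and Garc\'ia \cite[Theorem 1.1]{CFG}. For $s=\frac12$ and every large $k$, they obtain a $k$-fold symmetric solution $\te_k=\psi_k^3$ from the half-Yamabe equation. These solutions change sign, are not compactly supported, and have unbounded kinetic energy as $k\to\infty$. Along a subsequence,
\begin{equation}\label{E.CFG}
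\log k\,(\te_k+U^3)\longrightarrow f\quad\text{in }\mathcal D'(\RR^2)\,,\qquad U(x):=(1+|x|^2)^{-\frac12}\,,
\end{equation}
where $f$ is a circular vortex sheet plus a more regular term.

We know of no earlier example of a nonradial element of $\cS$, for any $s\in(0,1)$. Our first main result says that there are enough of them to approximate anything, and it determines the Sobolev spaces in which this happens. We call a function \emph{asymmetric} if the only isometry of $\RR^2$ that preserves it is the identity.

\begin{theorem}\label{T.density}
Let $0<s<1$. For every $f\in\Hs(\RR^2)$ there is a sequence of asymmetric functions $\te_n\in\cS$ such that
\[
\te_n\rightharpoonup f\quad\text{in }\Hs\qquad\text{and}\qquad\limsup_{n\to\infty}\|\te_n\|_{\Hs}\leq C\|f\|_{\Hs}\,,
\]
where $C$ depends only on $s$. Moreover:
\begin{itemize}
\item[(i)] If $\sigma<-s$, the asymmetric elements of $\cS$ are dense in $H^\sigma(\RR^2)$.
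\item[(ii)] If $\sigma\geq-s$, the set $\cS$ is nowhere dense in $H^\sigma(\RR^2)$.
\end{itemize}
\end{theorem}

The limit $f$ is not assumed to be stationary. In particular, \eqref{E.CFG} can be achieved with compact supports and with any right-hand side.

\begin{corollary}\label{C.distributions}
Let $0<s<1$, $g\in H^{-1}(\RR^2)$ and $f\in\mathcal D'(\RR^2)$, and let $(a_k)$ be any sequence of positive numbers. There are asymmetric $\te_k\in\cS$ such that $a_k(\te_k-g)\to f$ in $\mathcal D'(\RR^2)$.
\end{corollary}

Statements of this type are usually obtained by convex integration, and concern rough weak solutions. For SQG, that method gives nonuniqueness \cite{BSV}, an $h$-principle for the evolution problem \cite{IM}, and stationary weak solutions of negative regularity \cite{CKL}. For the stationary Euler equations, see \cite{ChSz}. The solutions in Theorem \ref{T.density} are classical. Part (ii) is the easy half, and is a form of the known weak rigidity of SQG; compare \cite[Theorem 1.6]{CKL}.

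When the limit is radial, one can ask for strong convergence. This is our second main result.

\begin{theorem}\label{T.radial}
Let $0<s<1$, let $k\geq2$ be an integer, and let $f$ be a radial function.
\begin{itemize}
\item[(i)] If $f\in L^p(\RR^2)$ with $1\leq p<\infty$, then $f$ is the limit in $L^p$ of nonradial $k$-fold symmetric elements of $\cS$. If $f\geq0$, they can be taken nonnegative.
\item[(ii)] If $f\in H^m(\RR^2)$ with $m\in\NN$, and $f$ is monotone in $|x|$, then $f$ is the limit in $H^m$ of nonradial $k$-fold symmetric elements of $\cS$.
\end{itemize}
\end{theorem}

Thus the profile $-U^3$ in \eqref{E.CFG} is a limit of nonradial stationary solutions in every $H^m$, for every fixed $k\geq2$. Part (i) shows that the rigidity of nonnegative smooth compactly supported stationary Euler vorticities \cite{GSPSY} fails for every $s\in(0,1)$. For patches, the corresponding failure was found in \cite{GS}.

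\subsection{Strategy of the proofs}
We do not solve a single equation $\te=F(\psi)$ in the plane. Instead, we glue nearly radial vortices, and use a different law on each annulus where $\te$ varies. A Lyapunov--Schmidt reduction shows that a nondegenerate radial vortex adapts to any small external stream function $h$, and is stationary as soon as the \emph{force} $\int\te\nabla h$ vanishes. A reduction with local laws was used in \cite{ADPMW} for the ground state of the fractional plasma problem; see \cite{EFR,EF} for the use of several laws in the Euler equation. We need sign-changing profiles, and obtain their nondegeneracy from a genericity argument in the spirit of \cite{Albert}.

For $s<1$ the kernel of $(-\Delta)^{-s}$ is not harmonic. Hence the radial multipoles $\Delta^m\delta_0$, which have no exterior field in the Euler case, exert forces on each other. (Nonlocality is also the source of the approximation theorem of \cite{DSV}.) We build a vortex with arbitrarily prescribed mass and radial multipoles, and put a copy at each vertex of a fine triangular lattice. The masses discretize $f$. The multipoles have high order, so that only neighbors interact appreciably, and each edge behaves like a bar whose tension we can choose. A triangulated truss can carry any load with zero total force and torque. Korn's inequality makes this quantitative, uniformly in the mesh, and a fixed point argument then cancels all the forces exactly. Balanced networks were used earlier in \cite{AMPW} to construct asymmetric solutions of semilinear elliptic equations.

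For Theorem \ref{T.radial}, we add to a radial vortex a regular polygon of $k$ satellites, either very close to its center or very far away. A polygon collapsing to the center also appears in the rotating Euler patches of \cite{BCGHM}.

\subsection{Organization of the paper}
Section \ref{S.prelim} contains a weighted commutator estimate and a discrete Korn inequality. In Section \ref{S.vortex} we study one vortex in an external field. Theorem \ref{T.density} and Corollary \ref{C.distributions} are proved in Section \ref{S.density}, and Theorem \ref{T.radial} in Section \ref{S.radial}. The appendix contains the computations on radial profiles.

\subsection{Notation}
We set $\al:=2-2s\in(0,2)$, so that $(-\Delta)^{-s}g=G*g$ with $G(x)=c_s|x|^{-\al}$ and $c_s>0$. The space $\Hs$ is the completion of $C_c^\infty$ for the norm $(\int g\,G*g)^{1/2}$. It embeds in $H^{-s}$. We write $(a,b)^\perp=(b,-a)$, $\mathbf e_1=(1,0)$, and $B=B_1(0)$. Radial functions are also viewed as functions of $r=|x|$, and a prime denotes $d/dr$. The symmetric gradient of a vector field is $\D u:=\frac12(\nabla u+\nabla u^T)$. A \emph{rigid field} is one of the form $R(x)=\xi+\omega x^\perp$. Constants $C$, and those implicit in $\ls$, may depend on $s$ and on the radial profiles under consideration. Other dependences are shown by subscripts or stated explicitly.

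\section{Preliminary estimates}\label{S.prelim}

We use the standard mapping properties of the Riesz potential on functions supported in a fixed disc. The map $g\mapsto G*g$ is compact from $L^2$ to $L^2_{\rm loc}$ and from $L^\infty$ to $C^0_{\rm loc}$. It sends $H^\beta$ to $H^{\beta+2s}_{\rm loc}$, and $C^\beta$ to $C^{\beta'}_{\rm loc}$ for $0\leq\beta<\beta'<\beta+2s$. Also, $G*g$ is smooth wherever $g$ is.

If $R$ is rigid, the operator $R\cdot\nabla$ is antisymmetric and commutes with convolution by $G$. Hence
\begin{equation}\label{E.self}
\int g\,R\cdot\nabla(G*g)\,dx=0\qquad\text{for all }g\in C_c^\infty\,.
\end{equation}
If $g\in C_c^\infty$, $\psi$ is smooth near $\supp g$, and $u=\nabla^\perp\zeta$ is a smooth divergence-free field, an integration by parts shows that
\begin{equation}\label{E.divfree}
\nabla^\perp\psi\cdot\nabla g=0\quad\Longrightarrow\quad\int g\,u\cdot\nabla\psi\,dx=0\,.
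\end{equation}

We also need the following known results. By \cite[Theorem 1.2]{GSU}, a function $w\in L^2$ such that $w$ and $(-\Delta)^sw$ vanish on a nonempty open set is zero. Taking $w=\pd_j(G*g)$, we get the unique continuation property
\begin{equation}\label{E.UCP}
g\in C_c^\infty\,,\quad g=G*g=0\ \text{ on a nonempty open set}\quad\Longrightarrow\quad g\equiv0\,.
\end{equation}
Let $P$ be a rhombus of side $L$ with angles $\frac\pi3,\frac{2\pi}3$, and let $u$ be a Lipschitz field on $P$. The $L^1$ Poincar\'e--Korn inequality \cite[Chapter II]{Temam} and the $L^p$ Korn inequality \cite{AD} state that
\begin{align}
\inf_{R\text{ rigid}}\|u-R\|_{L^1(P)}&\leq CL\,\|\D u\|_{L^1(P)}\,,\label{E.Korn1}\\
\inf_{R\text{ rigid}}\Big(L^{-1}\|u-R\|_{L^p(P)}+\|\nabla(u-R)\|_{L^p(P)}\Big)&\leq C_p\|\D u\|_{L^p(P)}\,,\qquad1<p<\infty\,.\label{E.Kornp}
\end{align}

\subsection{A weighted commutator estimate}
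The next lemma rests on the stress-energy tensor of the Caffarelli--Silvestre extension \cite{CS}, as in \cite{Due,Ser,RS}. What matters for us is that only the symmetric gradient appears.

\begin{lemma}\label{L.stress}
Let $f\in C_c^\infty$ and $\psi=G*f$. There is a continuous $W_0\geq0$, with $\int W_0\ls\|f\|_{\Hs}^2$ and $W_0(x)\leq C_f(1+|x|)^{-2-\al}$, such that
\[
\Big|\int f\,\nabla\psi\cdot u\,dx\Big|\leq\int W_0\,|\D u|\,dx
\]
for every compactly supported Lipschitz field $u$.
\end{lemma}

\begin{proof}
For $z>0$ let $\Phi(x,z):=c_s\int f(y)(|x-y|^2+z^2)^{-\al/2}dy$. Then $\operatorname{div}(z^{1-2s}\nabla\Phi)=0$. The functions $\nabla_x\Phi$ and $-z^{1-2s}\pd_z\Phi$ are bounded, and converge uniformly to $\nabla\psi$ and $2\pi c_sf$ as $z\to0$. At infinity, $|\nabla\Phi|\leq C_f|(x,z)|^{-1-\al}$. Put $\mathfrak e:=z^{1-2s}|\nabla\Phi|^2$. Testing the equation with $\Phi$ gives $\int_{z>0}\mathfrak e=2\pi c_s\|f\|_{\Hs}^2$.

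Fix a radial $\vp\in C_c^\infty(B)$ with $\int\vp=1$, and set $v(x,z):=\int\vp(y)u(x+zy)\,dy$. We test the equation with $v\cdot\nabla_x\Phi$ on $\{z>z_0\}$ and let $z_0\to0$. With $\D$ acting in $x$, this yields
\begin{equation}\label{E.stress}
2\pi c_s\int f\,\nabla\psi\cdot u=\int_{z>0}z^{1-2s}\Big(\nabla_x\Phi\cdot\D v\,\nabla_x\Phi-\tfrac12|\nabla\Phi|^2\tr\D v+\pd_z\Phi\;\pd_zv\cdot\nabla_x\Phi\Big)\,.
\end{equation}
Since $\vp$ is radial, $y\vp(y)=\nabla\zeta(y)$ for some $\zeta\in C_c^\infty(B)$. Therefore $\pd_zv_a=\sum_b\int\pd_b\zeta(y)(\pd_bu_a)(x+zy)\,dy$. We write $\pd_bu_a=2(\D u)_{ab}-\pd_au_b$ and integrate by parts twice in the last term, to get
\[
\pd_zv(x,z)=\int\big(2\D u-(\tr\D u)\,\mathrm{Id}\big)(x+zy)\,\nabla\zeta(y)\,dy\,.
\]
Hence $|\D v|+|\pd_zv|\ls z^{-2}\int_{B_z(x)}|\D u|$. By \eqref{E.stress} and Fubini's theorem, the inequality holds with
\[
W_0(x):=C\int_0^\infty z^{-2}\int_{B_z(x)}\mathfrak e(y,z)\,dy\,dz\,,
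\]
and $\int W_0\ls\int\mathfrak e$. The function $\sup_y\mathfrak e(y,z)$ is integrable in $z$, so $W_0$ is bounded and continuous. Finally, $|(y,z)|\gtrsim|x|+z$ for $y\in B_z(x)$. For large $|x|$ this gives $W_0(x)\leq C_f\int_0^\infty z^{\al-1}(|x|+z)^{-2-2\al}dz\leq C_f|x|^{-2-\al}$.
\end{proof}

Let $\Lambda$ be the triangular lattice generated by $\mathbf a_1=(1,0)$ and $\mathbf a_2=(\frac12,\frac{\sqrt3}2)$. For $L\in\NN$, set
\[
Q_L:=\{t_1\mathbf a_1+t_2\mathbf a_2:\ |t_1|,|t_2|\leq L\}\,.
\]

\begin{corollary}\label{C.stress}
Let $0\neq f\in C_c^\infty$ and $\psi=G*f$. There are a rhombus $Q=Q_{L_0}$, containing $\supp f$ in its interior, and a continuous $W:Q\to(0,\infty)$ with $\int_QW\ls\|f\|_{\Hs}^2$, such that
\[
\Big|\int f\,\nabla\psi\cdot u\,dx\Big|\leq\int_QW\,|\D u|\,dx\qquad\text{for every Lipschitz field $u$ on }Q\,.
\]
\end{corollary}

\begin{proof}
Take $L_0$ even and so large that $\supp f\subset Q_{L_0/2}$. By \eqref{E.self} we may subtract a rigid field from $u$. By \eqref{E.Korn1} we may thus assume that $\|u\|_{L^1(Q)}\ls L_0\|\D u\|_{L^1(Q)}$. Apply Lemma \ref{L.stress} to $\chi u$, where $\chi$ is a cutoff supported in $Q$, equal to $1$ on $Q_{L_0/2}$, with $|\nabla\chi|\ls L_0^{-1}$. We obtain the inequality with $W=W_0+C_fL_0^{-2-\al}$. The integral over $Q$ of the added constant tends to zero as $L_0\to\infty$.
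\end{proof}

\subsection{A discrete Korn inequality}\label{SS.Korn}
Let $V:=\Lambda\cap Q_L$, and let $E$ be the set of \emph{edges}, that is, of pairs $e=\{i,j\}\subset V$ with $|i-j|=1$. The edges divide $Q_L$ into equilateral triangles. For $u:V\to\RR^2$, let $\bar u$ be its piecewise affine interpolant, and define the elongation of $e=\{i,j\}$ by
\[
\ell_e(u):=(u_i-u_j)\cdot(i-j)\,.
\]
On each triangle, $|\D\bar u|$ is comparable to the sum of $|\ell_e(u)|$ over the three sides. For each $i\in V$ we fix a triangle $\triangle_i\subset Q_L$ with vertex $i$. Let
\[
R_i(x):=u_i+\omega_i(x-i)^\perp
\]
be the rigid field whose gradient is the antisymmetric part of $\nabla\bar u|_{\triangle_i}$. It depends linearly on $u$, and $\sum_i\omega_i^2\ls\sum_i|u_i|^2$. For $i\neq j$ we set
\[
N_{ij}(u):=|\omega_i-\omega_j|+\frac{1}{|i-j|}\,\Big|(R_i-R_j)\Big(\frac{i+j}2\Big)\Big|\,.
\]
Adding a rigid field to $u$ changes neither $\ell_e(u)$ nor $N_{ij}(u)$. Moreover,
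\begin{equation}\label{E.long}
|(u_i-u_j)\cdot(i-j)|=\big|(R_i-R_j)\big(\tfrac{i+j}2\big)\cdot(i-j)\big|\leq|i-j|^2N_{ij}(u)\,.
\end{equation}
Set $\eta:=\al/12$, and consider weights $\rho_i>0$ such that
\begin{equation}\label{E.temperate}
\rho_i\leq2|i-j|^\eta\rho_j\qquad\text{for all }i\neq j\text{ in }V\,.
\end{equation}
We put $w_e:=\rho_i\rho_j$ for $e=\{i,j\}$, and define the seminorm $[u]:=\sum_{e\in E}w_e|\ell_e(u)|$.

\begin{lemma}\label{L.Korn}
Uniformly in $u$ and in the weights satisfying \eqref{E.temperate},
\[
\sum_{i\neq j}\frac{\rho_i\rho_jN_{ij}(u)}{|i-j|^{\al+2}}\ls[u]\,,\qquad\text{and}\qquad\sum_{i\neq j}\frac{\rho_i\rho_jN_{ij}(u)}{|i-j|^{\al+1}}\leq o(L^s)\,[u]\quad\text{as }L\to\infty\,.
\]
\end{lemma}

\begin{proof}
We claim that, for every $k\in\NN$,
\begin{equation}\label{E.dyadic}
\sum_{k\leq|i-j|<2k}\rho_i\rho_jN_{ij}(u)\ls k^{2+3\eta}[u]\,.
\end{equation}
Cover $Q_L$, with bounded overlap, by lattice rhombi $P\subset Q_L$ of side $\min(10k,2L)$, in such a way that $\triangle_i\cup\triangle_j$ lies in one of them whenever $|i-j|<2k$. Fix $P$, and let $2-\frac2p=\eta$. After subtracting a rigid field from $u$, H\"older's inequality and \eqref{E.Kornp} give
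\[
k^{-1}\|\bar u\|_{L^1(P)}+\|\nabla\bar u\|_{L^1(P)}\ls k^\eta\|\D\bar u\|_{L^p(P)}\ls k^\eta\Big(\sum_{e\subset P}|\ell_e(u)|^p\Big)^{\frac1p}\leq k^\eta\sum_{e\subset P}|\ell_e(u)|\,.
\]
For the pairs in \eqref{E.dyadic} we have $N_{ij}\ls|\omega_i|+|\omega_j|+k^{-1}(|u_i|+|u_j|)$, and each vertex belongs to $O(k^2)$ of them. The sum of $N_{ij}$ over those with $\triangle_i\cup\triangle_j\subset P$ is therefore $\ls k^{2+\eta}\sum_{e\subset P}|\ell_e(u)|$. By \eqref{E.temperate}, $\rho_i\rho_j\ls k^{2\eta}w_e$ for $i,j\in P$ and $e\subset P$. Summing over $P$ proves \eqref{E.dyadic}.

The two sums in the statement are thus bounded by $C[u]\sum k^{-3\al/4}$ and $C[u]\sum k^{s-\al/4}$, where $k$ runs over the powers of $2$ in $[1,4L]$. The lemma follows.
\end{proof}

\section{A radial vortex in an external field}\label{S.vortex}

Let $\Theta\in C_c^\infty$ be radial and let $\Psi:=G*\Theta$. The function $\Psi'(r)/r$ is smooth on $\RR^2$, with value $\Psi''(0)$ at the origin. We say that $\Theta$ is \emph{admissible} if $\Psi'(r)/r$ has no zero in $\supp\nabla\Theta\cup\{0\}$. In that case
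\[
\nabla\Theta=a\nabla\Psi
\]
for a unique radial $a\in C_c^\infty$ supported in $\supp\nabla\Theta$. The space
\[
\cK(\Theta):=\{\phi\in L^2\text{ with compact support}:\ \phi=a\,G*\phi\}
\]
is finite dimensional, consists of smooth functions, and contains $\pd_1\Theta$ and $\pd_2\Theta$. We say that an admissible $\Theta$ is \emph{nondegenerate} if these two functions span $\cK(\Theta)$. Both notions are invariant under dilations and under multiplication by nonzero constants.

The following examples are verified in Appendix \ref{S.appendix}. Fix a smooth nonincreasing $\chi_0:\RR\to[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$.

\begin{lemma}\label{L.examples}
\textup{(i)} Every nonzero radially nonincreasing $\Theta\in C_c^\infty$ is admissible.

\textup{(ii)} Let $0<t_1<\dots<t_J$ and $\mu_1,\dots,\mu_J\in\RR\setminus\{0\}$, with $\sum_j\mu_jt_j^{-\al/2}\neq0$. For all small $\delta>0$, the function
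\[
\Theta(x)=\sum_{j=1}^J\mu_j\,\chi_0\Big(\frac{|x|^2-t_j}{\delta}\Big)
\]
is admissible, and $\Psi''(0)$ has the sign of $-\sum_j\mu_jt_j^{-\al/2}$.
\end{lemma}

\subsection{Linear theory}
Among the radial functions $Y\in C_c^\infty$ that are constant near the origin, let $\cY_+$ be the cone of the nonnegative ones. For $M\geq0$, let $\cY_M$ be the space of those with $\int Y|x|^{2m}dx=0$ for $0\leq m\leq M$.

\begin{lemma}\label{L.generic}
Let $\Theta^0$ be admissible, let $\cY$ be $\cY_+$ or $\cY_M$, and let $\|\cdot\|$ be any norm on $C_c^\infty$. There is $Y\in\cY$ with $\|Y\|<1$ such that $\Theta^0+Y$ is nondegenerate.
\end{lemma}

\begin{proof}
Among the admissible profiles $\Theta^0+Y$ with $Y\in\cY$ and $\|Y\|<1$, choose one, $\Theta$, for which $\cK:=\cK(\Theta)$ has minimal dimension. We show that $\Theta$ is nondegenerate.

If $g\in L^1$ has compact support, then for large $|x|$
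\begin{equation}\label{E.Kelvin}
G*g(x)=|x|^{-\al}A_g\Big(\frac x{|x|^2}\Big)\,,\qquad A_g(\xi):=c_s\int g(y)\big(1-2\xi\cdot y+|\xi|^2|y|^2\big)^{-\frac\al2}dy\,,
\end{equation}
and $A_g$ is analytic near $0$. Thus $r^{\al+1}\Psi'(r)$ is a convergent power series in $r^{-2}$ for large $r$. It is not the zero series, by \eqref{E.UCP}. Since also $\Psi''(0)\neq0$, the open set $I:=\{r>0:\Psi'(r)\neq0\}$ contains intervals $(0,r_0)$ and $(r_1,\infty)$.

In polar coordinates $(r,\vartheta)$, define an operator $\cT$ by $G*(w(r)\cos\vartheta)=(\cT w)(r)\cos\vartheta$. It is symmetric with respect to $r\,dr$, and $(G*Y)'=\cT Y'$ for radial $Y$. To each $\phi\in\cK$ we associate the functions on $I$
\[
\beta_\phi(r):=\frac1{2\pi\Psi'(r)^2}\int_0^{2\pi}(G*\phi)^2(r,\vartheta)\,d\vartheta\,,\qquad z:=\beta_\phi\Psi'\,.
\]
Note that $z=O(1/r)$ as $r\to0$. Products with $a$, $Y'$ or $\nabla\Theta$ are extended by zero outside $I$.

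\medbreak\noindent\textbf{Step 1.} \emph{On $I$, the function $z-\cT(az)$ coincides with an odd polynomial in $r$.}

Let $Y\in\cY$ with $Y'\in C_c^\infty(I)$. For small $t>0$, the profile $\Theta+tY$ is admissible and competes in the minimization. Its coefficient $a_t$ is supported in a fixed disc and satisfies, uniformly,
\[
\frac{a_t-a}t\longrightarrow\dot a:=\frac{Y'-a\,\cT Y'}{\Psi'}\qquad\text{as }t\to0\,.
\]
By minimality, $\cK(\Theta+tY)$ contains an $L^2$-orthonormal family with $\dim\cK$ elements. By compactness, these families converge along a sequence $t\to0$ to an orthonormal basis of $\cK$. For $\phi_t\in\cK(\Theta+tY)$, the identity $\int\phi_t\,G*\phi=\int\phi\,G*\phi_t$ reads
\[
\int(a_t-a)(G*\phi)(G*\phi_t)\,dx=0\,.
\]
Dividing by $t$ and passing to the limit, we get $\int\dot a\,(G*\phi)(G*\tilde\phi)=0$ for all $\tilde\phi\in\cK$. For $\tilde\phi=\phi$, the symmetry of $\cT$ turns this into
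\begin{equation}\label{E.variation}
\int_IY'\,\big(z-\cT(az)\big)\,r\,dr=0\,.
\end{equation}
If $\cY=\cY_M$, then $Y'$ can be any element of $C_c^\infty(I)$ with $\int Y'r^{2m+2}dr=0$ for $0\leq m\leq M$. Hence $z-\cT(az)$ is a linear combination of $r,r^3,\dots,r^{2M+1}$. Suppose now that $\cY=\cY_+$. Since $I$ is unbounded, every radial $Y\in C_c^\infty$ with $Y'\in C_c^\infty(I)$ is the difference of two nonnegative such functions. So \eqref{E.variation} gives $z-\cT(az)=0$ directly.

\medbreak\noindent\textbf{Step 2.} \emph{$z=\cT(az)$ on $I$.}

By \eqref{E.Kelvin} and parity, both $r^{2\al}\int_0^{2\pi}(G*\phi)^2d\vartheta$ and $r^{\al+1}\cT(az)$ are convergent power series in $r^{-2}$ for large $r$. Consequently, either $z-\cT(az)$ vanishes for large $r$, or it is asymptotic to $c\,r^{1-\al+2j}$ with $c\neq0$ and $j\in\mathbb Z$. Since $0<\al<2$, this exponent is not an odd integer. The polynomial of Step 1 is therefore zero.

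\medbreak\noindent\textbf{Step 3.} \emph{Conclusion.}

Since $az=O(1/r)$ and $\al<2$, we have $\cT(az)=o(1/r)$ as $r\to0$. Step 2 then forces $G*\phi(0)=0$, and hence
\begin{equation}\label{E.beta0}
\lim_{r\to0}\beta_\phi(r)=\frac{|\nabla(G*\phi)(0)|^2}{2\Psi''(0)^2}\,.
\end{equation}
In particular, $\tilde\phi:=\beta_\phi\,\pd_1\Theta=az\cos\vartheta$ is bounded. By Step 2, $G*\tilde\phi=\beta_\phi\,\pd_1\Psi$ on $\{|x|\in I\}$. Thus $\tilde\phi\in\cK$ and $\beta_{\tilde\phi}=\frac12\beta_\phi^2$. Iterating, all the functions $\beta_\phi^{2^j}\pd_1\Psi$, $j\geq0$, are restrictions of elements of the finite-dimensional space $G*\cK$. They are linearly dependent, so the values of $\beta_\phi$ are roots of a fixed nonzero polynomial. Being continuous, $\beta_\phi$ is constant on $(0,r_0)$. This holds for every $\phi\in\cK$.

Given $\phi\in\cK$, we can subtract a combination of $\pd_1\Theta$ and $\pd_2\Theta$ so that $\nabla(G*\phi)(0)=0$, because $\Psi''(0)\neq0$. By \eqref{E.beta0}, $\beta_\phi=0$ on $(0,r_0)$. Then $G*\phi$ and $\phi=a\,G*\phi$ vanish in $B_{r_0}(0)$, and $\phi\equiv0$ by \eqref{E.UCP}.
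\end{proof}

\subsection{Nonlinear theory}
The force and the torque that an external stream function $h$ exerts on $\te$ are
\[
F(\te,h):=\int\te\,\nabla h\,dx\,,\qquad T(\te,h):=\int\te\,x^\perp\cdot\nabla h\,dx\,.
\]
In the next statement, $M=-1$ means that the parameter $c$ is absent.

\begin{proposition}\label{P.vortex}
Let $\Theta\in C_c^\infty(B)$ be nondegenerate and let $M\geq-1$. There are a compact set $\cA\subset B$ and a Lipschitz map $S$, from a ball around the origin of $C(\overline B)\times\RR^{M+1}$ to $C(\overline B)$, such that $S(0,0)=\Theta$ and $\te=S(h,c)$ has the following properties.
\begin{itemize}
\item[(i)] $\supp(\te-\Theta)\subset\cA$, and $\int(\te-\Theta)|x|^{2m}dx=c_m$ for $0\leq m\leq M$. If $\Theta$ is constant near the origin, then $0\notin\cA$.
\item[(ii)] $S(h\circ O,c)=S(h,c)\circ O$ for every orthogonal map $O$.
\item[(iii)] If $h\in C^\infty(\overline B)$, then $\te\in C_c^\infty(B)$, and its derivatives are bounded in terms of those of $h$. Moreover,
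\[
|T(\te,h)|\leq|F(\te,h)|\,,\qquad\text{and}\qquad F(\te,h)=0\ \Longrightarrow\ \nabla^\perp(G*\te+h)\cdot\nabla\te=0\,.
\]
\item[(iv)] Suppose that $M=-1$ and $\Theta\in\cY_+$. If $h$ is smooth and $F(\te,h)=0$, then $\te\geq0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cA=\bigcup_j\cA_j\subset B$ be a finite disjoint union of closed annuli, and possibly one closed disc, all centered at the origin. We choose it so that $\supp\nabla\Theta\subset\operatorname{int}\cA$ and $\Psi'(r)/r\neq0$ on $\cA$. If $\Theta$ is constant near the origin, we use only annuli.

Let $Y$ be smooth and radial, with $\supp\nabla Y\subset\operatorname{int}\cA$. Both $Y$ and $\Psi$ are smooth functions of $r^2$, and $d\Psi/d(r^2)\neq0$ on $\cA_j$. Hence $Y=F_j^Y(\Psi)$ on $\cA_j$ for some $F_j^Y\in C^\infty(\RR)$. We take $F_j^Y$ constant near and beyond each value that $\Psi$ takes on $\pd\cA_j$. For $\psi$ uniformly close to $\Psi$ on $\cA$, define
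\[
Y\langle\psi\rangle:=F_j^Y(\psi)\ \text{ on }\cA_j\,,\qquad Y\langle\psi\rangle:=Y\ \text{ outside }\cA\,.
\]
Then $Y\langle\psi\rangle=Y$ in a fixed neighborhood of $\pd\cA$. If $\psi$ is smooth, so is $Y\langle\psi\rangle$, and $\nabla^\perp\psi\cdot\nabla Y\langle\psi\rangle=0$.

Choose radial functions $Y_0,\dots,Y_M,\chi\in C_c^\infty(\operatorname{int}\cA)$ with $\int Y_m|x|^{2m'}dx=\delta_{mm'}$ for $0\leq m,m'\leq M$, and $\int\chi(\pd_1\Psi)^2=1$. Set
\[
\Theta_m:=Y_m-a\,G*Y_m\,,\qquad Z:=\chi\nabla\Psi\,.
\]
Let $X$ be the space of continuous functions on $\RR^2$ that vanish outside $\cA$. Writing $\te=\Theta+\phi$ and $\psi=G*\te+h$, we solve for $(\phi,\nu,\lambda)\in X\times\RR^{M+1}\times\RR^2$ the system
\begin{equation}\label{E.system}
\te=\Theta\langle\psi\rangle+\sum_m\nu_m\Theta_m\langle\psi\rangle+\lambda\cdot Z\,,\qquad\int\phi\,|x|^{2m}=c_m\quad(0\leq m\leq M)\,,\qquad\int\phi\,\nabla\Theta=0\,.
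\end{equation}
It is smooth in $(\phi,\nu,\lambda,h,c)$ and holds when all of these vanish. At that point, its linearization in $(\phi,\nu,\lambda)$ is a compact perturbation of the identity. For an element of the kernel, $g:=\phi-\sum_m\nu_mY_m$ satisfies
\[
g-a\,G*g=\lambda\cdot Z\,.
\]
We integrate against $\nabla\Psi$. The left side gives $\int g\nabla\Psi-\int(G*g)\nabla\Theta=0$, and the right side gives $\lambda$. So $\lambda=0$, and by nondegeneracy $g$ is a combination of $\pd_1\Theta$ and $\pd_2\Theta$. The moment conditions now give $\nu=0$, and the last condition gives $\phi=0$. The linearization is thus invertible, and the implicit function theorem defines $S$. Property (i) is clear. Property (ii) follows from local uniqueness, since \eqref{E.system} is equivariant.

Let $h$ be smooth. The regularity in (iii) follows by bootstrapping in H\"older spaces in the first equation of \eqref{E.system}. That equation also gives $\nabla^\perp\psi\cdot\nabla(\te-\lambda\cdot Z)=0$. For a rigid field $R$, \eqref{E.self} and \eqref{E.divfree} then yield
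\[
\int\te\,R\cdot\nabla h=\int\te\,R\cdot\nabla\psi=\int(\lambda\cdot Z)\,R\cdot\nabla\psi=\int(\lambda\cdot Z)\,R\cdot\nabla\Psi-\int(\psi-\Psi)\,R\cdot\nabla(\lambda\cdot Z)\,.
\]
Taking $R$ constant and $R=x^\perp$, we obtain
\[
|F(\te,h)-\lambda|+|T(\te,h)|\leq C\|\psi-\Psi\|_{L^\infty(\cA)}|\lambda|\leq\tfrac12|\lambda|\,,
\]
after shrinking the ball. Hence $|T|\leq\frac12|\lambda|\leq|F|$, which proves (iii). In case (iv) we have $\lambda=0$, so $\te=\Theta\langle\psi\rangle$. All the $\cA_j$ are annuli, so this function takes its values in the range of $\Theta$.
\end{proof}

\subsection{Vortices with prescribed multipoles}
We apply Proposition \ref{P.vortex} to a very strong profile whose first radial moments vanish. A relatively small perturbation then produces moments of order one.

\begin{corollary}\label{C.block}
Let $M\geq0$, and let $\ep\in(0,\frac14)$ be small enough in terms of $M$. Write $B_\ep=B_\ep(0)$. There is a bounded continuous map
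\[
S_\ep:\ \{h\in C(\overline{B_\ep}):\|h\|_\infty\leq1\}\times[-1,1]^{M+1}\longrightarrow C(\overline{B_\ep})
\]
such that $\te=S_\ep(h,p)$ has compact support in $B_\ep$ and satisfies, for every smooth $\vp$,
\begin{equation}\label{E.multipole}
\Big|\int\te\vp\,dx-\sum_{m=0}^Mp_m\Delta^m\vp(0)\Big|\leq C_M\,\ep\,\|\nabla\vp\|_{C^{2M+1}(\overline{B_\ep})}\,.
\end{equation}
If $h$ is smooth, then $\te$ is smooth, $|T(\te,h)|\leq\ep|F(\te,h)|$, and $F(\te,h)=0$ implies $\nabla^\perp(G*\te+h)\cdot\nabla\te=0$.
\end{corollary}

\begin{proof}
In Lemma \ref{L.examples}(ii) take $t_j=j$ and $\mu_j=(-1)^j\binom{M+2}{j-1}$ for $1\leq j\leq M+3$. The sum $\sum_j\mu_jt_j^{-\al/2}$ is a finite difference of order $M+2$ of $t^{-\al/2}$. It is nonzero because no derivative of this function vanishes. For $\delta<1$,
\[
\int\chi_0\Big(\frac{|x|^2-t_j}\delta\Big)|x|^{2m}dx=-\frac\pi{m+1}\int_\RR\chi_0'(t)\,(t_j+\delta t)^{m+1}dt
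\]
is a polynomial of degree $m+1$ in $t_j$, which the finite difference annihilates if $m\leq M$. We thus get an admissible profile in $\cY_M$. By Lemma \ref{L.generic} and a dilation, there is a nondegenerate $\Theta\in\cY_M$ supported in $B$.

Let $S$ be the corresponding map, put $A:=\ep^{-2M-1}$, and define
\[
S_\ep(h,p)(x):=A\ep^{-2}S(\tilde h,c)(x/\ep)\,,\qquad\tilde h(y):=A^{-1}\ep^\al h(\ep y)\,,\qquad c_m:=A^{-1}\ep^{-2m}4^m(m!)^2p_m\,.
\]
This makes sense for small $\ep$, since $\|\tilde h\|_\infty+|c|\leq C_M\ep$. We have $(G*\te+h)(x)=A\ep^{-\al}(G*S(\tilde h,c)+\tilde h)(x/\ep)$, so the last assertion of the corollary is Proposition \ref{P.vortex}(iii) rescaled.

The function $\te^0:=S_\ep(0,p)$ is radial, with $\|\te^0\|_{L^1}\leq C_MA$ and $\int\te^0|x|^{2m}=4^m(m!)^2p_m$ for $m\leq M$. By Taylor's formula, the mean of $\vp$ over the circle of radius $r\leq\ep$ equals
\[
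\sum_{m=0}^M\frac{r^{2m}\Delta^m\vp(0)}{4^m(m!)^2}+O\big(\ep^{2M+2}\|\nabla^{2M+2}\vp\|_{L^\infty(B_\ep)}\big)\,.
\]
Since $A\ep^{2M+2}=\ep$, this proves \eqref{E.multipole} for $\te^0$. Finally, $\te-\te^0$ has integral zero and $L^1$ norm at most $C_MA\|\tilde h\|_\infty\leq C_M\ep^\al$. Its contribution is at most $C_M\ep^{1+\al}\|\nabla\vp\|_{L^\infty(B_\ep)}$.
\end{proof}

\section{The density theorem. Proof of Theorem \ref{T.density}}\label{S.density}

The core of Theorem \ref{T.density} is the case of a smooth limit.

\begin{proposition}\label{P.main}
Let $0\neq f\in C_c^\infty$. There are $\te_n\in\cS$, supported in a fixed compact set, such that $\te_n\to f$ in $\mathcal D'$ and $\limsup_n\|\te_n\|_{\Hs}\leq C\|f\|_{\Hs}$, with $C$ depending only on $s$.
\end{proposition}

The construction involves constants $C_0$, $\delta$, $M$ and $\ep$. They are chosen in this order and depend only on $s$. The integer $n$ is taken large at the end, depending also on $f$. We work on the unit lattice and rescale afterwards.

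\subsection{The ansatz}
Let $Q=Q_{L_0}$ and $W$ be given by Corollary \ref{C.stress}. We use the notation of Subsection \ref{SS.Korn} with $L=nL_0$. Let $\mathsf v=\sqrt3/2$ be the area of a cell of $\Lambda$. For $i\in V$, define the weight and the mass
\[
\rho_i:=\big(C_0W(i/n)\big)^{\frac12}\,,\qquad q_i:=\mathsf v\,n^{-s}f(i/n)\,.
\]
Since $W$ is continuous and positive on the compact set $Q$, condition \eqref{E.temperate} holds for large $n$. Indeed, it is automatic if $|i-j|^{2\eta}\geq\max W/\min W$, and for the other pairs it follows from uniform continuity. Also, for large $n$,
\begin{equation}\label{E.qsmall}
|q_i|\leq C_fn^{-s}\rho_i\leq\rho_i\,.
\end{equation}

Next we choose the multipoles. From $\Delta|x|^{-\gamma}=\gamma^2|x|^{-\gamma-2}$ we get, for $x\neq0$,
\[
\nabla\Delta^mG(x)=-b_m\,\frac{x}{|x|^{\al+2m+2}}\,,\qquad b_0=\al c_s\,,\qquad\frac{b_{m+1}}{b_m}=(\al+2m)(\al+2m+2)\,.
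\]
The sequence $(b_m)$ is log-convex and tends to infinity. Hence
\[
\Gamma(m,m'):=\frac{b_{m+m'}}{\sqrt{b_{2m}b_{2m'}}}\leq1\,,\qquad\Gamma(m,m)=1\,.
\]
For fixed $m$, the ratio $\Gamma(m,m'+1)/\Gamma(m,m')$ tends to $\frac14$, so $\Gamma(m,m')\to0$ as $m'\to\infty$.

Color the edges of $\Lambda$ with a finite number $K$ of colors, so that two distinct edges have different colors whenever an endpoint of one is equal or adjacent to an endpoint of the other. A greedy coloring does this with an absolute constant $K$. Given $\delta>0$, choose integers $1\leq m_1<\dots<m_K=:M$ such that
\begin{equation}\label{E.orders}
3^{1-2m_1}\leq\delta\,,\qquad b_{2m_k}\geq1\ \text{ for all }k\,,\qquad\Gamma(m_k,m_l)\leq\delta\ \text{ for }k\neq l\,.
\end{equation}
We write $m(e):=m_k$ if the edge $e$ has color $k$, and we fix an orientation of each edge.

The unknowns are the external fields $h=(h_i)_{i\in V}$ and the tensions $\tau=(\tau_e)_{e\in E}$. They range over the compact convex set
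\[
\cX:=\big\{(h,\tau)\in C(\overline{B_\ep})^V\times[-1,1]^E:\ h_i(0)=0\text{ and }\operatorname{Lip}h_i\leq\ep^{-1}\text{ for all }i\big\}\,.
\]
Let $(h,\tau)\in\cX$. Set $t_{i,e}:=\tau_e$ if $i$ is the first endpoint of $e$, and $t_{i,e}:=1$ if it is the second. Define $p^i\in[-1,1]^{M+1}$ by
\[
p^i_0:=q_i/\rho_i\,,\qquad p^i_{m(e)}:=t_{i,e}\,b_{2m(e)}^{-1/2}\quad\text{for }e\in E\text{ with }i\in e\,,
\]
the other entries being zero. The vortex at $i$, and the stream function that the other vortices generate, are
\[
\te^i:=\rho_i\,S_\ep(h_i,p^i)(\cdot-i)\,,\qquad H_i:=\sum_{j\neq i}G*\te^j\,.
\]
By \eqref{E.multipole}, with $\delta_i$ the Dirac mass at $i$,
\begin{equation}\label{E.split}
\te^i=q_i\delta_i+P_i+r_i\,,\qquad P_i:=\rho_i\sum_{e\ni i}t_{i,e}\,b_{2m(e)}^{-1/2}\,\Delta^{m(e)}\delta_i\,,
\end{equation}
where
\begin{equation}\label{E.Pr}
|\langle P_i,\vp\rangle|+\ep^{-1}|\langle r_i,\vp\rangle|\leq C_M\,\rho_i\,\|\nabla\vp\|_{C^{2M+1}(\overline{B_\ep(i)})}\,.
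\end{equation}

\begin{lemma}\label{L.field}
If $n$ is large, then $|\nabla H_i|\leq C_M\rho_i$ on $\overline{B_\ep(i)}$ for all $i\in V$ and all $(h,\tau)\in\cX$.
\end{lemma}

\begin{proof}
By \eqref{E.split} and \eqref{E.Pr}, on that disc
\[
|\nabla H_i|\leq C\sum_{j\neq i}\frac{|q_j|}{|i-j|^{\al+1}}+C_M\sum_{j\neq i}\frac{\rho_j}{|i-j|^{\al+2}}\,.
\]
The second sum is $\ls\rho_i$ by \eqref{E.temperate}, because $\eta<\al$. The first is at most $C_fn^{-s}\sum_{k=1}^{4L}k^{-\al}$, which tends to zero because $1-\al<s$. Since the $\rho_i$ are bounded below independently of $n$, the lemma follows.
\end{proof}

\subsection{Expansion of the forces}
Let $F_i:=\int\te^i\nabla H_i$ and $T_i:=\int\te^i(x-i)^\perp\cdot\nabla H_i$. Their work along a displacement $u:V\to\RR^2$ is the linear functional
\begin{equation}\label{E.work}
\cL(u):=\sum_{i\in V}\big(F_i\cdot u_i+T_i\,\omega_i\big)=\sum_{i\in V}\int\te^i\,R_i\cdot\nabla H_i\,dx\,.
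\end{equation}
The next lemma says that, up to a controlled error, $\cL$ is the work done by bars with tensions $w_e\tau_e$.

\begin{lemma}\label{L.expansion}
There is a choice of $C_0$ and $\delta$, depending only on $s$, with the following property. If $\ep$ is small in terms of $s$, and $n$ is large, then
\[
\cE(u):=\cL(u)+\sum_{e\in E}w_e\tau_e\ell_e(u)\qquad\text{satisfies}\qquad|\cE(u)|\leq\tfrac12[u]
\]
for all $u:V\to\RR^2$ and all $(h,\tau)\in\cX$.
\end{lemma}

\begin{proof}
Since $\nabla G$ is odd, we can write $\cL$ as a sum over unordered pairs of distinct vertices:
\[
\cL(u)=\sum_{\{i,j\}}\langle\te^i\otimes\te^j,\Phi_{ij}\rangle\,,\qquad\Phi_{ij}(x,y):=\nabla G(x-y)\cdot\big(R_i(x)-R_j(y)\big)\,.
\]
The vector $R_j(x)-R_j(y)$ is orthogonal to $x-y$, so $\Phi_{ij}(x,y)=\nabla G(x-y)\cdot(R_i-R_j)(x)$. Hence, on $B_{1/4}(i)\times B_{1/4}(j)$,
\begin{equation}\label{E.Phi}
|\nabla_x^a\nabla_y^b\Phi_{ij}|\leq C_{a,b}\,N_{ij}(u)\,|i-j|^{-\al-a-b}\qquad\text{for all }a,b\geq0\,.
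\end{equation}
We insert \eqref{E.split} and estimate four groups of terms.

\medbreak\noindent\textbf{Step 1.} \emph{The terms $P_i\otimes P_j$.}

We have $\Phi_{ij}=(R_i(x)\cdot\nabla_x+R_j(y)\cdot\nabla_y)G(x-y)$, and this first-order operator commutes with $\Delta_x$ and $\Delta_y$. Therefore
\[
\langle P_i\otimes P_j,\Phi_{ij}\rangle=-\rho_i\rho_j\,(u_i-u_j)\cdot(i-j)\sum_{e\ni i}\sum_{e'\ni j}\frac{t_{i,e}\,t_{j,e'}\,\Gamma(m(e),m(e'))}{|i-j|^{\al+2+2m(e)+2m(e')}}\,.
\]
The double sum has at most $36$ terms. If $\{i,j\}$ is an edge, the term $e=e'=\{i,j\}$ contributes exactly $-w_e\tau_e\ell_e(u)$. In each of the other terms the two edges have different colors, so $\Gamma\leq\delta$. If $\{i,j\}$ is not an edge, then $|i-j|\geq\sqrt3$. By \eqref{E.long} and \eqref{E.orders}, the whole expression is then at most
\[
36\,\rho_i\rho_jN_{ij}(u)\,|i-j|^{-\al-4m_1}\leq36\,\delta\,\rho_i\rho_jN_{ij}(u)\,|i-j|^{-\al-2}\,.
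\]
By Lemma \ref{L.Korn}, this group equals $-\sum_ew_e\tau_e\ell_e(u)$ up to an error $C\delta[u]$, where $C$ does not depend on $M$. We fix $\delta$ so that $C\delta\leq\frac18$, and then fix $m_1,\dots,m_K=M$ as in \eqref{E.orders}.

\medbreak\noindent\textbf{Step 2.} \emph{The terms $P_i\otimes r_j$, $r_i\otimes P_j$ and $r_i\otimes r_j$.}

By \eqref{E.Pr}, these involve at least one derivative of $\Phi_{ij}$ in each variable, and at least one factor $\ep$. By \eqref{E.Phi} and Lemma \ref{L.Korn}, their sum is bounded by
\[
C_M\,\ep\sum_{i\neq j}\rho_i\rho_jN_{ij}(u)|i-j|^{-\al-2}\leq C_M\,\ep\,[u]\leq\tfrac18[u]
\]
if $\ep$ is small.

\medbreak\noindent\textbf{Step 3.} \emph{The terms with exactly one mass.}

These involve at least one derivative of $\Phi_{ij}$. By \eqref{E.qsmall}, \eqref{E.Pr}, \eqref{E.Phi} and Lemma \ref{L.Korn}, their sum is bounded by
\[
C_{M,f}\,n^{-s}\sum_{i\neq j}\rho_i\rho_jN_{ij}(u)|i-j|^{-\al-1}\leq o(1)\,[u]\qquad\text{as }n\to\infty\,.
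\]

\medbreak\noindent\textbf{Step 4.} \emph{The terms with two masses.}

Their sum is
\[
\cL_0(u):=\sum_{\{i,j\}}q_iq_j\nabla G(i-j)\cdot(u_i-u_j)=\sum_iq_iu_i\cdot\sum_{j\neq i}q_j\nabla G(i-j)\,.
\]
It vanishes on rigid fields. By \eqref{E.Korn1}, we may thus assume that
\begin{equation}\label{E.normalization}
\sum_i|u_i|\ls\|\bar u\|_{L^1(Q_L)}\leq C_f\,n\,[u]\,.
\end{equation}
Let $\psi=G*f$ and $x=i/n$. By the symmetry of the lattice,
\[
\sum_{j\neq i}q_j\nabla G(i-j)=n^{s-1}\,\frac{\mathsf v}{2n^2}\sum_{y\in n^{-1}\Lambda\setminus\{0\}}\big(f(x-y)-f(x+y)\big)\nabla G(y)=n^{s-1}\big(\nabla\psi(x)+o(1)\big)\,.
\]
The Riemann sums converge uniformly in $x\in Q$, because the summand has bounded support, is smooth for $y\neq0$, and is $O(|y|^{-\al})$ with $\al<2$.

Put $g:=f\nabla\psi$, which is supported in the interior of $Q$. The piecewise affine hat function of an interior vertex has integral $\mathsf v$. Hence
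\[
\cL_0(u)=\frac{\mathsf v}n\sum_i\big(g(i/n)+o(1)\big)\cdot u_i=\frac1n\int_{Q_L}g(y/n)\cdot\bar u(y)\,dy+\frac{o(1)}n\sum_i|u_i|\,.
\]
The last term is $o(1)[u]$ by \eqref{E.normalization}. Corollary \ref{C.stress}, applied to $x\mapsto\bar u(nx)$, bounds the other term by
\[
\int_{Q_L}W(y/n)\,|\D\bar u(y)|\,dy\leq\frac C{C_0}\,[u]
\]
for large $n$, with $C$ an absolute constant. We take $C_0=8C$.

Adding the four groups, we obtain $|\cE(u)|\leq(\frac38+o(1))[u]$.
\end{proof}

\subsection{Balancing the forces}

\begin{proof}[Proof of Proposition \ref{P.main}]
We define a continuous map $(h,\tau)\mapsto(\hat h,\hat\tau)$ from $\cX$ to itself. First,
\[
\hat h_i(x):=\rho_i^{-1}\big(H_i(i+x)-H_i(i)\big)\,.
\]
By Lemma \ref{L.field}, $\operatorname{Lip}\hat h_i\leq C_M\leq\ep^{-1}$ if $\ep$ is small. Next, by Lemma \ref{L.expansion} and the Hahn--Banach theorem, the linear system
\begin{equation}\label{E.tau}
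\sum_{e\in E}w_e\hat\tau_e\ell_e(u)=\cE(u)\qquad\text{for all }u:V\to\RR^2
\end{equation}
has a solution in $[-\frac12,\frac12]^E$. Fix $r\in(1,\infty)$ with $(\#E)^{1/r}\leq2$, and let $\hat\tau$ be the solution of \eqref{E.tau} that minimizes $(\sum_e|\hat\tau_e|^r)^{1/r}$. This norm is strictly convex and the dimension is finite, so $\hat\tau$ is unique and depends continuously on $\cE$. Its norm is at most $\frac12(\#E)^{1/r}\leq1$, so $\hat\tau\in[-1,1]^E$.

By Schauder's theorem, the map has a fixed point. There the $h_i$ are smooth, and \eqref{E.tau} says that $\cL\equiv0$. By Corollary \ref{C.block}, the $\te^i$ are smooth and $|T_i|\leq\ep|F_i|$. Taking $u_i=F_i$ in \eqref{E.work}, we get
\[
\sum_i|F_i|^2\leq\ep\sum_i|F_i|\,|\omega_i|\leq C\ep\sum_i|F_i|^2\,.
\]
So all the forces vanish if $\ep$ is small. This is the last condition on $\ep$, which is now fixed in terms of $s$. Let $\te:=\sum_i\te^i$. On $B_\ep(i)$, the function $G*\te$ equals $G*\te^i+\rho_ih_i(\cdot-i)$ up to a constant. Corollary \ref{C.block} then gives $\te\in\cS$, and therefore
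\[
\te_n(x):=n^s\te(nx)\in\cS\,.
\]
These functions are supported in a fixed neighborhood of $Q$.

It remains to pass to the limit. Let $D_i\supset B_{1/2}(i)$ be the hexagonal Voronoi cell of $i$ in $\Lambda$, which has area $\mathsf v$. Write
\[
\te=\bar\te+\tilde\te\,,\qquad\bar\te:=n^{-s}\sum_{i\in V}f(i/n)\mathbf 1_{D_i}\,.
\]
The functions $n^s\bar\te(n\,\cdot)$ have uniformly bounded supports and converge uniformly to $f$, hence also in $\Hs$. By \eqref{E.multipole} we have $\int\te^i=q_i$, so $\tilde\te$ has mean zero on each $D_i$. Also $|\tilde\te|\ls\rho_i$ on $D_i$, because $\ep$ and $M$ depend only on $s$. Consequently, for $\vp\in C_c^\infty$,
\[
\Big|\int n^s\tilde\te(nx)\vp(x)\,dx\Big|\leq C_f\,n^{s-1}\|\nabla\vp\|_\infty\longrightarrow0\,.
\]
Thus $\te_n\to f$ in $\mathcal D'$. The same two properties of $\tilde\te$ give
\[
\Big|\int\tilde\te\vp\Big|\ls\sum_i\rho_i\Big(\iint_{D_i\times D_i}\frac{|\vp(x)-\vp(y)|^2}{|x-y|^{2+2s}}\,dx\,dy\Big)^{\frac12}\ls\Big(\sum_i\rho_i^2\Big)^{\frac12}\|\vp\|_{\dot H^s}\,.
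\]
By duality and scaling, for large $n$,
\[
\|n^s\tilde\te(n\,\cdot)\|_{\Hs}^2=n^{-2}\|\tilde\te\|_{\Hs}^2\ls n^{-2}\sum_i\rho_i^2\ls\int_QW\ls\|f\|_{\Hs}^2\,.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T.density}}

\begin{proof}[Proof of Theorem \ref{T.density}]
The functions $\te_n$ of Proposition \ref{P.main} converge to $f$ in $H^\sigma$ for every $\sigma<-s$, by Rellich's theorem. If $f$ is asymmetric, so is $\te_n$ for large $n$. Indeed, a nontrivial isometry preserving $\te_n$ fixes the barycenter of $|\te_n|$, which stays in a bounded set. It is thus a reflection or a rotation, and in the second case some power of it has angle in $[\frac\pi2,\frac{3\pi}2]$. If this happened for infinitely many $n$, a subsequence of these isometries would converge to a nontrivial isometry preserving $f$.

Asymmetric elements of $C_c^\infty$ are dense in $\Hs$. To see this, modify a given function of $C_c^\infty$ by a bounded amount on three tiny discs, so that it attains its maximum exactly at the vertices of a scalene triangle.

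Given $f\in\Hs$ and $\sigma<-s$, choose asymmetric $f_n\in C_c^\infty$ converging to $f$ in $\Hs$. By the above, there are asymmetric $\te_n\in\cS$ with $\|\te_n-f_n\|_{H^\sigma}\leq\frac1n$ and $\|\te_n\|_{\Hs}\leq C\|f_n\|_{\Hs}$. This sequence converges to $f$ in $H^\sigma$ and is bounded in $\Hs$, so it converges weakly in $\Hs$. This proves the first assertion. It also proves (i), since $\Hs$ is dense in $H^\sigma$.

To prove (ii), fix a divergence-free $u\in C_c^\infty$ with $u=\mathbf e_1$ on $B$ and $u=0$ on $B_1(4\mathbf e_1)$. Consider the quadratic form
\[
\cQ(\te):=\int\te\,u\cdot\nabla(G*\te)\,dx\,,\qquad\te\in C_c^\infty\,.
\]
By \eqref{E.divfree}, it vanishes on $\cS$. It does not vanish identically: if $g_1\in C_c^\infty(B)$ and $g_2\in C_c^\infty(B_1(4\mathbf e_1))$ are nonnegative and nonzero, then \eqref{E.self} gives $\cQ(g_1+g_2)=\int g_1\,\pd_1(G*g_2)>0$. Let $\chi\in C_c^\infty$ equal $1$ near $\supp u$. Then
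\[
\cQ(\te)=\cQ(\chi\te)+\iint u(x)\cdot\nabla G(x-y)\,(1-\chi(y))\,\te(x)\te(y)\,dx\,dy\,.
\]
By Lemma \ref{L.stress}, $|\cQ(\chi\te)|\ls\|\chi\te\|_{\Hs}^2\ls\|\te\|_{H^{-s}}^2$. Here the last inequality holds because, for $s<1$, multiplication by $\chi$ maps $\dot H^s$ to $H^s$. The kernel of the double integral is smooth and belongs to $L^2(\RR^4)$ together with all its derivatives, so that term obeys the same bound. Hence $\cQ$ extends to a nonzero continuous quadratic form on $H^\sigma$ for each $\sigma\geq-s$. Its zero set is closed, has empty interior, and contains $\cS$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.distributions}]
Take $f_k\in C_c^\infty$ with $f_k\to f$ in $\mathcal D'$. By Theorem \ref{T.density}(i), there are asymmetric $\te_k\in\cS$ with $\|\te_k-g-f_k/a_k\|_{H^{-1}}\leq1/(ka_k)$.
\end{proof}

\section{Nonradial solutions near radial ones. Proof of Theorem \ref{T.radial}}\label{S.radial}

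In this section the constants may also depend on the fixed integer $k\geq2$.

\subsection{A polygon of satellites}

\begin{proposition}\label{P.polygon}
Let $\Theta$ be nondegenerate.
\begin{itemize}
\item[(a)] If $\Theta$ is constant near the origin, it is a uniform limit of nonradial $k$-fold symmetric elements of $\cS$ supported in a fixed disc. They can be taken nonnegative if $\Theta\geq0$ and $\Psi''(0)>0$.
\item[(b)] If $\int\Theta\neq0$, there are nonradial $k$-fold symmetric elements of $\cS$ that converge to $\Theta$ in every $H^m$.
\end{itemize}
\end{proposition}

\begin{proof}
After a dilation, $\supp\Theta\subset B$. By Lemmas \ref{L.examples}(i) and \ref{L.generic}, there is a nondegenerate $\Theta^*\in\cY_+$ supported in $B$ with $\int\Theta^*=1$. Let $S$ and $S^*$ be the maps that Proposition \ref{P.vortex} associates with $\Theta$ and $\Theta^*$ for $M=-1$.

We fix a small $\ep>0$. Then we let $d\to0$ in case (a), and $d\to\infty$ in case (b). Set $\xi_j:=d(\cos\frac{2\pi j}k,\sin\frac{2\pi j}k)$ for $0\leq j<k$. There is $\Sigma>0$, independent of $d$, such that
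\[
\sum_{j=1}^{k-1}\nabla G(\xi_0-\xi_j)=-\Sigma\,d^{-\al-1}\mathbf e_1\,.
\]
Put $\gamma:=d^{\al+1}\Psi'(d)/\Sigma$. In case (a), $d^{-\al-2}\gamma\to\Psi''(0)/\Sigma\neq0$. In case (b), $\gamma\to-\al c_s\Sigma^{-1}\int\Theta\neq0$.

The unknowns are $t\in[\frac12,\frac32]$ and two functions $h,h^*\in C(\overline B)$ of norm at most $\ep$. We require both functions to be even in $x_2$, and $h$ to be $k$-fold symmetric. Define
\[
\te^c:=S(h)\,,\qquad\te^0(x):=\frac{t\gamma}{(\ep d)^2}\,S^*(h^*)\Big(\frac{x-\xi_0}{\ep d}\Big)\,,
\]
and let $\te^j$ be $\te^0$ rotated by the angle $2\pi j/k$. The external stream function acting on $\te^0$ is $H:=G*(\te^c+\sum_{j\geq1}\te^j)$. It is smooth on $\overline{B_{\ep d}(\xi_0)}$, near which $\te^c+\sum_{j\geq1}\te^j$ is constant. We claim that on this disc
\begin{equation}\label{E.gradH}
\nabla H=\Psi'(d)\big((1-t)\mathbf e_1+O(\ep)\big)\,.
\end{equation}
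Since $\|S^*(h^*)-\Theta^*\|_\infty\ls\ep$, the other satellites contribute $t\gamma d^{-\al-1}(-\Sigma\mathbf e_1+O(\ep))=\Psi'(d)(-t\mathbf e_1+O(\ep))$. In both cases $\nabla\Psi=\Psi'(d)(\mathbf e_1+O(\ep))$ on the disc. It remains to consider $G*(\te^c-\Theta)$, where $\te^c-\Theta=O(\ep)$ is supported in $\cA$. In case (b), its gradient is $O(\ep d^{-\al-1})$. In case (a), its gradient vanishes at the origin by symmetry, and its Hessian is $O(\ep)$ near the origin because $0\notin\cA$. So its gradient is $O(\ep d)$. Both bounds are $O(\ep|\Psi'(d)|)$, and \eqref{E.gradH} follows.

Consider the map $(h,h^*,t)\mapsto(\hat h,\hat h^*,\hat t)$ given by
\[
\hat h:=\sum_{j=0}^{k-1}G*\te^j\,,\qquad\hat h^*(y):=\frac{(\ep d)^\al}{t\gamma}\big(H(\xi_0+\ep dy)-H(\xi_0)\big)\,,\qquad\hat t:=t+\frac1{t\gamma\Psi'(d)}\int\te^0\,\pd_1H\,.
\]
It is continuous and compact, and it preserves the symmetries. By \eqref{E.gradH}, $\|\hat h^*\|_\infty\ls\ep^{1+\al}$ and $\hat t=1+O(\ep)$. Moreover, $\|\hat h\|_\infty\ls|\gamma|(\ep d)^{-\al}$, which tends to zero in both cases. For $\ep$ small, and then $d$ close to its limit, Schauder's theorem therefore gives a fixed point.

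At the fixed point $h^*$ is smooth. Hence so are the $\te^j$, then $h$, and then $\te^c$. The force $F(\te^c,h)$ vanishes by the $k$-fold symmetry. The second component of $F(\te^0,H)$ vanishes by evenness, and the first because $\hat t=t$. By Proposition \ref{P.vortex}(iii),
\[
\te:=\te^c+\sum_{j=0}^{k-1}\te^j\in\cS\,.
\]
This function is $k$-fold symmetric and compactly supported, so it could only be radial about the origin. In the annulus $\big||x|-d\big|<\ep d$ it is constant outside the $k$ discs $B_{\ep d}(\xi_j)$, but it is not constant. Hence it is nonradial.

In both cases, $\|\te^c-\Theta\|_\infty\ls\|h\|_\infty\to0$. In case (a), also $\|\te^0\|_\infty\ls\ep^{-2}d^\al\to0$. If $\Theta\geq0$ and $\Psi''(0)>0$, then $\gamma>0$, and $\te\geq0$ by Proposition \ref{P.vortex}(iv). In case (b), $|\nabla^mH|\leq C_md^{-\al-m}$ on $B_{\ep d}(\xi_0)$, and $h$ obeys the same bounds on $B$. So $h$ and $h^*$, and with them $S(h)$ and $S^*(h^*)$, are bounded in every $C^m$ as $d\to\infty$. It follows that $\|\te^0\|_{H^m}\leq C_m(\ep d)^{-1}\to0$ and, by interpolation, that $\te^c\to\Theta$ in every $H^m$.
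\end{proof}

\subsection{Proof of Theorem \ref{T.radial}}

\begin{proof}[Proof of Theorem \ref{T.radial}]
(i) Approximate $f$ in $L^p$ by a nonzero step function $g=\sum_j\mu_j\mathbf 1_{\{|x|^2<t_j\}}$, with distinct $t_j>0$ and all $\mu_j\neq0$. If $f\geq0$, we take $g$ nonnegative and equal to zero near the origin. Then
\[
\sum_j\mu_jt_j^{-\al/2}=-\al\int_0^\infty g(r)\,r^{-\al-1}dr<0\,.
\]
For general $f$, a small change of $\mu_1$ makes this sum nonzero. Lemma \ref{L.examples}(ii) gives an admissible profile that is close to $g$ in $L^p$ and constant near the origin. If $f\geq0$, it is nonnegative and has $\Psi''(0)>0$. We apply Lemma \ref{L.generic} with $\cY_+$, taking as norm a large multiple of $\|Y\|_{L^p}+|(G*Y)''(0)|$. This makes the profile nondegenerate and keeps all these properties. Proposition \ref{P.polygon}(a) concludes the proof.

(ii) Since $\cS=-\cS$, we may assume that $f$ is nonincreasing, hence nonnegative. Multiply $f$ by a radially nonincreasing cutoff, and convolve with a radially nonincreasing mollifier. Both operations preserve radial monotonicity. Adding a small bump if necessary, we see that $f$ is a limit in $H^m$ of nonzero nonincreasing profiles in $C_c^\infty$. These are admissible by Lemma \ref{L.examples}(i). Lemma \ref{L.generic} with $\cY_+$ provides nondegenerate profiles with positive integral that are arbitrarily close to them in $H^m$, and Proposition \ref{P.polygon}(b) applies.
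\end{proof}

\appendix
\section{Computations on radial profiles}\label{S.appendix}

\begin{proof}[Proof of Lemma \ref{L.examples}]
Writing $\pd_1\Psi=G*\pd_1\Theta$ and $\Delta\Psi(0)=-\int\nabla G\cdot\nabla\Theta$ in polar coordinates, we get
\begin{equation}\label{E.radialFormulas}
\Psi'(r)=\int_0^\infty\mathsf k(r,\varrho)\,\Theta'(\varrho)\,d\varrho\,,\qquad\Psi''(0)=\pi\al c_s\int_0^\infty\varrho^{-\al}\,\Theta'(\varrho)\,d\varrho\,,
\end{equation}
where
\[
\mathsf k(r,\varrho)=c_s\,\varrho\,(r\varrho)^{-\frac\al2}\,\kappa\Big(\frac{|r-\varrho|}{\sqrt{r\varrho}}\Big)\,,\qquad\kappa(d):=\int_{-\pi}^\pi\frac{\cos\vartheta\,d\vartheta}{\big(d^2+4\sin^2(\vartheta/2)\big)^{\al/2}}\,.
\]
The denominator is a decreasing function of $\cos\vartheta$, so $\kappa>0$. This proves (i).

For (ii), put $r_j=\sqrt{t_j}$. We have $-\Theta'=\sum_j\mu_jg_j$, where $g_j$ is a probability density on $(0,\infty)$, bounded by $C/\delta$ and supported in an interval $I_j\ni r_j$ of length $O(\delta)$. By \eqref{E.radialFormulas}, $\Psi''(0)\to-\pi\al c_s\sum_j\mu_jt_j^{-\al/2}$ as $\delta\to0$. Since $\mathsf k$ is smooth off the diagonal,
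\begin{equation}\label{E.shell}
-\Psi'(r)=\mu_j\int\mathsf k(r,\varrho)g_j(\varrho)\,d\varrho+\sum_{l\neq j}\mu_l\,\mathsf k(r_j,r_l)+O(\delta)\qquad\text{for }r\in I_j\,.
\end{equation}
If $\al\geq1$, then $\kappa(d)\to+\infty$ as $d\to0$. The first term in \eqref{E.shell} dominates, and $\Psi'\neq0$ on $I_j$ for small $\delta$.

If $\al<1$, the substitution $\vartheta=d\,t$ and dominated convergence give
\[
\lim_{d\to0}\frac{\kappa(0)-\kappa(d)}{d^{1-\al}}=\int_\RR\big(|t|^{-\al}-(1+t^2)^{-\frac\al2}\big)\,dt\in(0,\infty)\,.
\]
Hence there are constants $A_j\in\RR$ and $C_j>0$, independent of $\delta$, such that uniformly in $r\in I_j$
\[
-\Psi'(r)=A_j-\mu_j\big(C_j+o(1)\big)\int|r-\varrho|^{1-\al}g_j(\varrho)\,d\varrho+O(\delta)\,.
\]
The integral lies between two positive multiples of $\delta^{1-\al}$. If $A_j\neq0$, the first term dominates. If $A_j=0$, the second does. In either case $\Psi'\neq0$ on $I_j$ for small $\delta$.
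\end{proof}

\end{document}
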